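\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]
\newtheorem*{QA}{Question A}
\newtheorem*{QB}{Question B}
\numberwithin{equation}{section}

\newcommand{\nC}{\mathbb{C}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\nA}{\mathbb{A}}
\newcommand{\nN}{\mathbb{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}

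\begin{document}

\title[Asymptotic regularity of singular varieties]{Asymptotic regularity of singular projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective variety of degree $d$ with ideal sheaf $\sI_X$. We show that the Eisenbud--Goto bound fails even asymptotically: the limit of $\reg\sI_X^p/p$, which depends only on the integral closure of $\sI_X$, can be much larger than $d$. We first construct rational ruled surfaces in $\nP^4$ for which this limit is at least $(\frac12-o(1))d^{3/2}$. It follows that the asymptotic bound holds in a given dimension and codimension only if one of the two equals one. We then show that no polynomial in $d$ bounds the limit for all varieties.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $X\subset\nP^r$ be a nondegenerate variety over $\nC$ of dimension $n\geq 1$, codimension $c\geq 1$ and degree $d$, and let $\sI_X$ be its ideal sheaf. Eisenbud and Goto \cite{EG} conjectured that the Castelnuovo--Mumford regularity of $X$ satisfies
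\begin{equation}\label{eqEG}
\reg\sI_X\leq d-c+1.
\end{equation}
For curves this is a theorem of Gruson, Lazarsfeld and Peskine \cite{GLP}. McCullough and Peeva \cite{MP} disproved the conjecture, and showed that the regularity is not bounded by any polynomial in $d$. Further counterexamples were obtained from Rees algebras by Caviglia, Chardin, McCullough, Peeva and Varbaro \cite{CCMPV} and from unprojections by Choe \cite{Choe}. Han and Kwak \cite{HK} found counterexamples among surfaces in $\nP^4$.

High powers of an ideal are usually much better behaved than the ideal itself. Cutkosky, Herzog and Trung \cite{CHT} and Kodiyalam \cite{Kod} proved that the regularity of the powers of a homogeneous ideal is eventually a linear function, and Kodiyalam identified its slope as the least degree in which a reduction is generated. For sheaves, Cutkosky, Ein and Lazarsfeld \cite{CEL} proved that the \emph{asymptotic regularity}
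$$s(\sI_X)=\lim_{p\to\infty}\frac{\reg\sI_X^p}{p}$$
exists and is a nef threshold on the blowing-up along $\sI_X$. Thus the doubly exponential regularity of the Mayr--Meyer ideals \cite{MM}, on which the superpolynomial examples of \cite{MP} are built, disappears in the limit. Moreover, a minimal generator of large degree has no effect on the limit if it is integral over the equations of small degree. So the failure of \eqref{eqEG} leaves two questions open.

\begin{QA}
Does the Eisenbud--Goto bound hold asymptotically? That is, do we always have $s(\sI_X)\leq d-c+1$, or at least $s(\sI_X)\leq d$?
\end{QA}

\begin{QB}
Is $s(\sI_X)$ bounded by a polynomial in $d$?
\end{QB}

\noindent We do not know of a place where these were stated as conjectures, but there is classical evidence for them. By Mumford's construction \cite{Mum}, cones of degree $d$ generate $\sI_X$ away from the singular locus of $X$. This gives $s(\sI_X)\leq d$ whenever $X$ has only isolated singularities (Remark \ref{rmkiso}). In general it would be enough to know that the equations of degree $d$ define $X$ up to integral closure.

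We answer both questions in the negative. The first already fails for a surface with a multiple line.

\begin{theorem}\label{thmA}
Let $n,c,k\geq 2$ be integers and put $g=k(k+3)/2$. There is a nondegenerate variety $X\subset\nP^{n+c}$ of dimension $n$ such that
$$\deg X=cg-1\qquad\text{and}\qquad s(\sI_X)\geq k+\frac{(k-1)(g-1)}{c-1}.$$
It is a rational ruled surface if $n=2$, and a cone over such a surface if $n>2$.
\end{theorem}

For $n=c=2$ and $k=3$ this is a surface of degree $17$ in $\nP^4$ with $\reg\sI_X^p\geq 19p$ for every $p\geq 1$. For $n=c=2$ and $k\to\infty$ the lower bound is asymptotic to $\frac12d^{3/2}$. In particular the ordinary regularity of surfaces in $\nP^4$ is not bounded by a linear function of the degree. We are not aware of an earlier family of surfaces with this property. The theorem decides Question A in every dimension and codimension.

\begin{corollary}\label{corA}
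Fix $n,c\geq 1$. If $n=1$ or $c=1$, then $s(\sI_X)\leq d-c+1$ for every nondegenerate variety $X$ of dimension $n$, codimension $c$ and degree $d$. Otherwise the ratio $s(\sI_X)/d$ is unbounded on these varieties.
\end{corollary}

A different construction answers Question B.

\begin{theorem}\label{thmB}
Let $m,w\geq 2$ be integers. There is a nondegenerate rational variety $X\subset\nP^{4m+6}$ of dimension $2m+5$ such that
$$\deg X\leq 3^{2m+2}(2w+1)^3\qquad\text{and}\qquad s(\sI_X)\geq 1+\binom{w+m-1}{m-1}.$$
Consequently, for every polynomial $Q$ there is a variety $X$ with $s(\sI_X)>Q(\deg X)$.
\end{theorem}

For such a variety, the equations of degree at most $Q(\deg X)$ fail to define $X$ even up to integral closure (Lemma \ref{lemclosure}). Since $\reg\sI_X\geq s(\sI_X)$, Theorem \ref{thmB} strengthens the non-polynomiality theorem of \cite{MP}. Its proof does not use the Mayr--Meyer ideals.

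Both theorems come from one mechanism. We arrange that $X$ is singular along a curve, and that the initial forms of lowest order of $\sI_X$ along this curve are the multiples of a single form whose coefficients have very large degree. This property passes to powers and to integral closures. Ullery \cite{Ull} earlier produced nonreduced schemes of high regularity by prescribing their first-order structure along a linear space. All our examples have non-isolated singularities, and they say nothing about \eqref{eqEG} for smooth varieties.

The paper is organized as follows. Section 2 recalls the $s$-invariant and gives the lower bound for it that we use. Theorem \ref{thmA} and Corollary \ref{corA} are proved in Section 3, and Theorem \ref{thmB} in Section 4.

\section{Regularity, integral closure and the $s$-invariant}

\noindent We work over $\nC$, and varieties are reduced and irreducible. A coherent sheaf $\sJ$ on $\nP^r$ is \emph{$e$-regular} if $H^i(\nP^r,\sJ(e-i))=0$ for all $i>0$, and $\reg\sJ$ is the least such $e$. If $\sJ$ is $e$-regular, then $\sJ(e)$ is globally generated \cite[Theorem 1.8.3]{Laz}. We write $H$ for the hyperplane class of $\nP^r$ and for its pullbacks.

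\begin{definition}
Let $\sI\subsetneq\sO_{\nP^r}$ be a nonzero ideal sheaf. Let $W\to\nP^r$ be the normalized blowing-up along $\sI$, and write $\sI\cdot\sO_W=\sO_W(-E)$. The \emph{$s$-invariant} of $\sI$ is
$$s(\sI):=\min\{\,s\in\mathbb{R}\mid sH-E\text{ is nef}\,\}.$$
\end{definition}

The theorem of \cite{CEL} quoted above says that $s(\sI)=\lim_p\reg\sI^p/p$; see also \cite[Section 5.4]{Laz}. For our examples only its elementary half matters, and we record it here.

\begin{lemma}\label{lemclosure}
Let $p\geq1$ and let $\sJ$ be an ideal sheaf with the same integral closure as $\sI^p$. If $\sJ(e)$ is globally generated, then $e\geq p\cdot s(\sI)$. In particular
$$\reg\sI^p\geq p\cdot s(\sI)\qquad\text{and}\qquad\reg\overline{\sI^p}\geq p\cdot s(\sI),$$
and no reduction of $\sI$ is generated by forms of degree less than $s(\sI)$.
\end{lemma}

\begin{proof}
Since $W$ is normal, we have $\sJ\cdot\sO_W=\sO_W(-pE)$. Hence $eH-pE$ is base point free, and therefore nef.
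\end{proof}

We shall estimate $s(\sI)$ by restricting $\sI$ to a surface.

\begin{lemma}\label{lemsurface}
Let $S\to\nP^r$ be a morphism from a nonsingular projective surface and let $\Gamma\subset S$ be a nonsingular irreducible curve. Suppose that
$$\sI\cdot\sO_S=\sO_S(-k\Gamma)\cdot\fb,$$
where $k\geq0$ and $\fb$ is an ideal sheaf with $\fb\cdot\sO_\Gamma\neq0$. Then
$$s(\sI)\,(H\cdot\Gamma)\geq k\,(\Gamma^2)+\length(\sO_\Gamma/\fb\cdot\sO_\Gamma).$$
\end{lemma}

\begin{proof}
Choose a projective birational morphism $\mu:S'\to S$, with $S'$ nonsingular, which is an isomorphism outside the zero locus of $\fb$ and satisfies $\fb\cdot\sO_{S'}=\sO_{S'}(-B)$ for an effective divisor $B$. Then $\sI\cdot\sO_{S'}=\sO_{S'}(-k\mu^*\Gamma-B)$. So $S'\to\nP^r$ factors through $W$, and
$$s(\sI)H-k\mu^*\Gamma-B$$
is nef. The strict transform $\Gamma'$ of $\Gamma$ maps isomorphically to $\Gamma$ and is not contained in $B$. Hence $(B\cdot\Gamma')=\length(\sO_\Gamma/\fb\cdot\sO_\Gamma)$. Intersecting the nef class above with $\Gamma'$ gives the inequality.
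\end{proof}

\begin{remark}\label{rmkiso}
Let $X$ be a variety of degree $d$. The proof of \cite[Theorem 1]{Mum} shows that $\sI_X(d)$ is globally generated at each point of $\nP^r$ which is not a singular point of $X$. Suppose that $X$ has finitely many singular points. Then a curve in the base locus of $|dH-E|$ lies in a fiber of $W\to\nP^r$, where $-E$ is ample. Thus $s(\sI_X)\leq d$. So a variety with $s(\sI_X)>d$ must be singular along a curve.
\end{remark}

\section{Asymptotic regularity of ruled surfaces}

\noindent In this section we fix $k\geq2$ and put
$$g=k(k+3)/2,\qquad N=(k-1)(g-1).$$
Let $V$ be the space of forms of degree $k$ in $x=(x_0,x_1,x_2)$. It has dimension $g+1$, so $g$ general points of $\nP^2$ lie on exactly one curve of degree $k$. We first move the $g$ points in a one-parameter family of small degree, and show that the equation of this curve then has degree $N$ in the parameter. Our surface will be swept out by cones over these sets of points.

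\begin{lemma}\label{lempoints}
\begin{enumerate}
\item The set of $(v_1,\dots,v_g)\in(\nC^3)^g$ for which the evaluation map $V\to\nC^g$ is not surjective has codimension at least two.
\item There is a triple $v\in(\nC[u]/(u^g))^3$ for which the evaluation map $V\to\nC[u]/(u^g)$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Delta(v_0,\dots,v_g)$ be the determinant of the evaluation map $V\to\nC^{g+1}$ at $g+1$ vectors. It is a nonzero polynomial, homogeneous of degree $k$ in each $v_i$. Its zero locus is the image of
$$Z=\{([G],v_0,\dots,v_g)\in\nP^g\times(\nC^3)^{g+1}\mid G(v_0)=\dots=G(v_g)=0\},$$
where $\nP^g$ is the space of lines in $V$. Since $Z$ is cut out by $g+1$ equations, each of its components has dimension at least $g+2(g+1)$. Every fiber of $Z\to\nP^g$ has dimension $2(g+1)$, so each component dominates $\nP^g$. The fiber over an irreducible form is irreducible. Hence $Z$ is irreducible, and $\Delta$ is a scalar multiple of a power of an irreducible polynomial. This polynomial involves $v_0$.

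Suppose that the set in (1) contains a hypersurface, with irreducible equation $f(v_1,\dots,v_g)$. Then $\Delta$ vanishes wherever $f$ does, so $f$ divides $\Delta$. This is impossible because $f$ does not involve $v_0$.

(2) Take $v=(1,\,1+u,\,(1+u)^{k+1})$. The monomials of degree $k$ evaluate to the powers $(1+u)^e$, where $e=i+(k+1)j$ with $i,j\geq0$ and $i+j\leq k$. These $g+1$ exponents are distinct. By Vandermonde's determinant, the matrix of coefficients $\binom{e}{l}$, $0\leq l<g$, has rank $g$.
\end{proof}

Let $C$ and $L$ be two copies of $\nP^1$, with coordinates $u=(u_0,u_1)$ and $t=(t_0,t_1)$. Let $a:C\to L$ be the morphism given by $a(u)=(u_0^g,u_1^g)$. By a form of bidegree $(i,j)$ we mean a polynomial which is homogeneous of degree $i$ in $t$ and of degree $j$ in $x$.

\begin{proposition}\label{propcurve}
Let $b=(b_0,b_1,b_2)$ be a general triple of forms of degree $g-1$ in $u$. Then $b$ has no base points, and $(a,b):C\to L\times\nP^2$ is injective. Moreover there is a nonzero form $F$ of bidegree $(N,k)$ with the following properties.
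\begin{enumerate}
\item A form of bidegree $(i,k)$ vanishes on the image of $C$ if and only if it is the product of $F$ with a form in $t$.
\item No nonzero form of bidegree $(i,j)$ with $j<k$ vanishes on the image of $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\sE=a_*\sO_C(k(g-1))$. This is a vector bundle of rank $g$ on $L$. Comparing Euler characteristics gives
$$\deg\sE=k(g-1)+1-g=N.$$
Each $b$ in $P:=H^0(C,\sO_C(g-1))^{\oplus3}$ defines, by the substitution $x=b(u)$, a morphism
$$\ev_b:V\otimes\sO_L\longrightarrow\sE.$$

\begin{claim}\label{claimsurj}
For general $b\in P$ the morphism $\ev_b$ is surjective.
\end{claim}

\textit{Proof of Claim \ref{claimsurj}.} For $t\in L$ let $C_t$ be the scheme-theoretic fiber of $a$. The fiber of $\ev_b$ at $t$ is the evaluation map
$$V\longrightarrow H^0(C_t,\sO_{C_t}(k(g-1))).$$
Let $\Sigma\subset L\times P$ be the closed set of pairs $(t,b)$ for which this map is not surjective. Since $C_t$ has length $g$, restriction is an isomorphism
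$$P\simeq H^0(C_t,\sO_{C_t}(g-1))^{\oplus3}.$$
If $t\neq0,\infty$, then $C_t$ is reduced, and Lemma \ref{lempoints}(1) shows that $\Sigma_t$ has codimension at least two in $P$. If $t=0$ or $t=\infty$, then $C_t\simeq\Spec\nC[u]/(u^g)$, and Lemma \ref{lempoints}(2) shows that $\Sigma_t\neq P$. Therefore $\dim\Sigma<\dim P$, and $\Sigma$ does not dominate $P$. This proves the claim.\\

Fix such a triple $b$. Surjectivity on each $C_t$ implies that $b$ vanishes nowhere and that it separates the points of $C_t$. Hence $(a,b)$ is an injective morphism. The kernel of $\ev_b$ is a line bundle of degree $-N$, so there is an exact sequence
$$0\longrightarrow\sO_L(-N)\stackrel{F}{\longrightarrow}V\otimes\sO_L\longrightarrow\sE\longrightarrow0,$$
where $F$ is a form of bidegree $(N,k)$. Twisting by $\sO_L(i)$ and taking global sections proves (1).

Suppose that a nonzero form $G$ of bidegree $(i,j)$, with $j<k$, vanishes on the image of $C$. By (1), both $x_0^{k-j}G$ and $x_1^{k-j}G$ lie in $\nC[t_0,t_1]\cdot F$. But they are linearly independent over $\nC[t_0,t_1]$. This contradiction proves (2).
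\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmA}]
Assume first that $n=2$. Put $m=c-1$ and write
$$\nu(t)=(t_0^m,t_0^{m-1}t_1,\dots,t_1^m).$$
We use coordinates $(z,x)=(z_0,\dots,z_m,x_0,x_1,x_2)$ on $\nP^{m+3}=\nP^{c+2}$. Take $b$ and $F$ as in Proposition \ref{propcurve}, and let $X$ be the union of the lines
$$\{[\alpha\,\nu(a(u)):\beta\,b(u)]\mid[\alpha:\beta]\in\nP^1\},\qquad u\in C.$$
Thus $X$ is the image of the ruled surface $R=\nP(\sO_C(mg)\oplus\sO_C(g-1))$ under a base point free subsystem of $|\sO_R(1)|$. A point of $X$ with $z\neq0$ and $x\neq0$ determines the point $(a(u),b(u))\in L\times\nP^2$, and hence $u\in C$. So $R\to X$ is birational, and
$$\deg X=mg+(g-1)=cg-1.$$

The homogeneous ideal $I_X$ is bigraded by the degrees in $z$ and $x$. A bihomogeneous form $G(z,x)$ lies in $I_X$ exactly when $G(\nu(t),x)$ vanishes on the image of $C$. Since $k\geq2$, Proposition \ref{propcurve}(2) shows in particular that $X$ is nondegenerate.

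Choose $v\in\nC^3$ such that the binary form $F(t,v)$ is nonzero. Let $S=\nP(\sO_L(m)\oplus\sO_L)$, and map it to $\nP^{m+3}$ by
$$(t,[\alpha:\beta])\longmapsto[\alpha\,\nu(t):\beta v].$$
Let $\Gamma\simeq L$ be the section $\beta=0$. It is the pullback of a hyperplane $x_j=0$ with $v_j\neq 0$, so $(H\cdot\Gamma)=(\Gamma^2)=m$.

\begin{claim}\label{claimrestr}
We have $\sI_X\cdot\sO_S=\sO_S(-k\Gamma)\cdot\fb$, where $\fb\cdot\sO_\Gamma$ is the ideal sheaf generated by $F(t,v)$.
\end{claim}

\textit{Proof of Claim \ref{claimrestr}.} Near $\Gamma$ we may set $\alpha=1$. A form $G\in I_X$ of degree $i$ in $z$ and degree $j$ in $x$ then pulls back to $\beta^jG(\nu(t),v)$. By Proposition \ref{propcurve}, this is zero if $j<k$, and it is a multiple of $\beta^kF(t,v)$ if $j=k$. If $j>k$ it is a multiple of $\beta^{k+1}$. Hence the factorization exists, and $\fb\cdot\sO_\Gamma\subseteq(F(t,v))$.

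Conversely, choose $i$ with $mi\geq N$. Each of the forms $t_0^{mi-N}F$ and $t_1^{mi-N}F$ can be written as $G(\nu(t),x)$, and then $G\in I_X$. This gives the opposite inclusion and proves the claim.\\

Lemma \ref{lemsurface} now gives $m\cdot s(\sI_X)\geq km+N$, which is the required bound.

If $n>2$, let $X'\subset\nP^{n+c}$ be the cone defined by the same equations in $n-2$ additional variables. It is nondegenerate and has the same degree as $X$. Its ideal sheaf restricts to $\sI_X$ on the original $\nP^{c+2}$, so the same surface $S$ gives the same bound for $s(\sI_{X'})$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{corA}]
The bound \eqref{eqEG} is trivial for $c=1$ and is the theorem of \cite{GLP} for $n=1$. It implies $s(\sI_X)\leq d-c+1$ by Lemma \ref{lemclosure}. If $n,c\geq2$, the varieties of Theorem \ref{thmA} satisfy
$$\frac{s(\sI_X)}{\deg X}\geq\frac{(k-1)(g-1)}{c(c-1)g},$$
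and the right-hand side tends to infinity with $k$.
\end{proof}

\begin{remark}
When $n=c=2$ the form $F$ is itself an equation of $X$. It is a minimal generator of $I_X$, of degree $N+k=(k-1)g+1$, while $\deg X=2g-1$. For $k=3$ the surface has multiplicity nine along the line $x=0$. The form $F$ is then the cubic through nine moving points, and its coefficients have degree $16$ in $t$. We do not know whether $3/2$ is the optimal exponent for surfaces.
\end{remark}

\section{Asymptotic regularity in higher dimension}

\noindent In this section we prove Theorem \ref{thmB}. We first construct a module with only two relations of large degree, and an element of it whose annihilator vanishes at many points of a line. The relations are binomial and act as rewriting rules, an idea that goes back to Mayr and Meyer \cite{MM}. We then pass to a Rees algebra, whose defining equations record syzygies. This way of producing prime ideals is taken from \cite{MP} and \cite{CCMPV}.

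Fix $m,w\geq2$ and distinct prime numbers $\lambda_1,\dots,\lambda_m$. We use multi-index notation for $\alpha\in\nN^m$. The numbers $\lambda^\alpha$ are pairwise distinct, so the polynomial
$$\Phi(t)=\prod_{|\alpha|=w}(t-\lambda^\alpha)$$
has simple roots. Its degree is $\binom{w+m-1}{m-1}$. Let
$$A=\nC[t,y,z,x_1,\dots,x_m,u_1,\dots,u_m],$$
graded so that $t$ has degree zero and the other variables have degree one. For $f\in A$ we denote by $f_0\in\nC[t]$ its component of degree zero. In the free module $A\xi_1\oplus A\xi_2$ consider the elements
\begin{align*}
p_i&=(x_iz-u_iy)\,\xi_1, & q_i&=(x_iz-\lambda_iu_iy)\,\xi_2\qquad(1\leq i\leq m),\\
r_1&=y^w(\xi_1-\xi_2), & r_2&=z^w(t\xi_1-\xi_2),
\end{align*}
and let $M$ be the submodule that they generate. Finally put
$$h=(x_1+\dots+x_m)^wz^w\xi_1.$$

\begin{proposition}\label{propcolon}
We have $\Phi h\in M$. Conversely, if $f\in A$ and $fh\in M$, then $\Phi$ divides $f_0$.
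\end{proposition}

\begin{proof}
Fix $\alpha$ with $|\alpha|=w$. Using in turn $r_2$, the $q_i$, $r_1$ and the $p_i$, we obtain congruences modulo $M$:
$$t\,x^\alpha z^w\xi_1\equiv x^\alpha z^w\xi_2\equiv\lambda^\alpha u^\alpha y^w\xi_2\equiv\lambda^\alpha u^\alpha y^w\xi_1\equiv\lambda^\alpha x^\alpha z^w\xi_1.$$
So $(t-\lambda^\alpha)x^\alpha z^w\xi_1\in M$. Expanding $h$ proves the first assertion.

For the converse, keep $\alpha$ fixed. Call a monomial of $A$ \emph{admissible} if it has the form
$$\mu=t^jx^\beta u^\gamma y^{|\gamma|}z^{|\beta|}\qquad\text{with }\beta+\gamma=\alpha.$$
Define a $\nC$-linear map $\theta:A\xi_1\oplus A\xi_2\to\nC$ by
$$\theta(\mu\xi_1)=(\lambda^\alpha)^j,\qquad\theta(\mu\xi_2)=(\lambda^\alpha)^j\lambda^\beta$$
for admissible $\mu$, and by $\theta(\mu\xi_1)=\theta(\mu\xi_2)=0$ for all other monomials.

\begin{claim}\label{claimtheta}
The map $\theta$ vanishes on $M$.
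\end{claim}

\textit{Proof of Claim \ref{claimtheta}.} Let $\mu=t^jx^\beta u^\gamma y^az^b$ be an arbitrary monomial, and let $e_i\in\nN^m$ be the $i$-th unit vector. Each of the monomials $\mu x_iz$ and $\mu u_iy$ is admissible exactly when
$$\beta+\gamma+e_i=\alpha,\qquad a=|\gamma|,\qquad b=|\beta|.$$
If these conditions fail, $\theta$ vanishes on both terms of $\mu p_i$ and of $\mu q_i$. If they hold, then
$$\theta(\mu p_i)=(\lambda^\alpha)^j(1-1)=0,\qquad\theta(\mu q_i)=(\lambda^\alpha)^j(\lambda^{\beta+e_i}-\lambda_i\lambda^\beta)=0.$$

If $\mu y^w$ is admissible, then $|\gamma|\geq w$, which forces $\beta=0$. Thus $\theta(\mu r_1)=(\lambda^\alpha)^j(1-1)=0$. If $\mu z^w$ is admissible, then $|\beta|\geq w$, which forces $\beta=\alpha$. Thus $\theta(\mu r_2)=(\lambda^\alpha)^{j+1}-(\lambda^\alpha)^j\lambda^\alpha=0$. In the inadmissible cases $\theta$ again vanishes on both terms. This proves the claim.\\

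Now suppose that $fh\in M$. Since $h$ and the generators of $M$ are homogeneous, we have $f_0h\in M$. Therefore
$$0=\theta(f_0h)=\frac{w!}{\alpha_1!\cdots\alpha_m!}\,f_0(\lambda^\alpha).$$
This holds for every $\alpha$ with $|\alpha|=w$, so $\Phi$ divides $f_0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmB}]
Regard the $p_i$, $q_i$, $r_i$ and $h$ as polynomials in $A[\xi_1,\xi_2]$. Let $J$ be the kernel of the homomorphism of $A$-algebras
$$A[T_1,\dots,T_{2m+2},T]\longrightarrow A[\xi_1,\xi_2]$$
which sends $T_1,\dots,T_{2m+2}$ to $p_1,\dots,p_m,q_1,\dots,q_m,r_1,r_2$ and sends $T$ to $h$. Let $\varphi:\nA^{2m+5}\to\nA^{4m+6}$ be the corresponding morphism, and let $X\subset\nP^{4m+6}$ be the closure of its image. The affine part of $X$ is defined by the prime ideal $J$.

The components of $\varphi$, together with the constant $1$, are linearly independent over $\nC$. So $X$ is nondegenerate. Since $\xi_1$ and $\xi_2$ can be recovered rationally from $p_1$, $q_1$ and the variables of $A$, the morphism $\varphi$ is birational onto $X$. Thus $X$ is rational of dimension $2m+5$.

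\begin{claim}\label{claimdeg}
We have $\deg X\leq3^{2m+2}(2w+1)^3$.
\end{claim}

\textit{Proof of Claim \ref{claimdeg}.} A general linear subspace of codimension $2m+5$ meets $X$ in $\deg X$ distinct points, all lying in an open set over which $\varphi$ is an isomorphism. Their preimages are isolated solutions of $2m+5$ equations, each a linear combination of $1$ and the components of $\varphi$. By Gaussian elimination we may assume that at most three of these equations involve $r_1$, $r_2$ or $h$. Those have total degree at most $2w+1$, and the others have total degree at most $3$. The number of isolated solutions is at most the product of the degrees, by B\'ezout's theorem \cite[Example 12.3.1]{Ful}. This proves the claim.\\

Let $S\subset\nP^{4m+6}$ be the closure of the affine plane on which all coordinates other than $t$ and $T$ vanish. Let $\Gamma\subset S$ be the line $T=0$. We compute the restriction of $J$ to this affine plane.

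The ideal $J$ is homogeneous with respect to the total degree in $T_1,\dots,T_{2m+2},T$, and its component of degree zero is trivial. An element of degree at least two restricts to a multiple of $T^2$. An element of degree one has the form $fT+\sum_i g_iT_i$ with $f,g_i\in A$, and it restricts to $f_0T$. The coefficients $f$ which occur are exactly those with $fh\in M$. By Proposition \ref{propcolon}, it follows that
$$\sI_X\cdot\sO_S=\sO_S(-\Gamma)\cdot\fb,$$
where $\fb\cdot\sO_\Gamma$ is generated by $\Phi$ on the affine part of $\Gamma$. Since $(H\cdot\Gamma)=(\Gamma^2)=1$, Lemma \ref{lemsurface} gives
$$s(\sI_X)\geq1+\deg\Phi=1+\binom{w+m-1}{m-1}.$$

Finally let $Q$ be a polynomial of degree $e$, and fix $m=3e+2$. As $w\to\infty$ we have $Q(\deg X)=O(w^{3e})$, whereas $s(\sI_X)\geq w^{3e+1}/(3e+1)!$. Hence $s(\sI_X)>Q(\deg X)$ for all large $w$.
\end{proof}

\begin{remark}
The same lower bounds hold for the homogeneous prime ideal $I_X$. Indeed $I_X^p$ is generated in degrees at most $\reg I_X^p$, so Lemma \ref{lemclosure} gives $\reg I_X^p\geq p\cdot s(\sI_X)$ for all $p\geq1$. Thus the slope of the eventually linear function $p\mapsto\reg I^p$, for homogeneous prime ideals $I$, is not bounded by any polynomial in the multiplicity of the quotient ring.
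\end{remark}

\begin{thebibliography}{CCMPV}

\bibitem[CCMPV]{CCMPV} G.~Caviglia, M.~Chardin, J.~McCullough, I.~Peeva and M.~Varbaro, \emph{Regularity of prime ideals}, Math. Z. \textbf{291} (2019), 421--435.

\bibitem[Ch]{Choe} J.~Choe, \emph{Castelnuovo--Mumford regularity of unprojections and the Eisenbud--Goto regularity conjecture}, preprint, 2022.

\bibitem[CEL]{CEL} S.~D.~Cutkosky, L.~Ein and R.~Lazarsfeld, \emph{Positivity and complexity of ideal sheaves}, Math. Ann. \textbf{321} (2001), 213--234.

\bibitem[CHT]{CHT} S.~D.~Cutkosky, J.~Herzog and N.~V.~Trung, \emph{Asymptotic behaviour of the Castelnuovo--Mumford regularity}, Compositio Math. \textbf{118} (1999), 243--261.

\bibitem[EG]{EG} D.~Eisenbud and S.~Goto, \emph{Linear free resolutions and minimal multiplicity}, J. Algebra \textbf{88} (1984), 89--133.

\bibitem[Fu]{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

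\bibitem[GLP]{GLP} L.~Gruson, R.~Lazarsfeld and C.~Peskine, \emph{On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math. \textbf{72} (1983), 491--506.

\bibitem[HK]{HK} J.~I.~Han and S.~Kwak, \emph{Surface counterexamples to the Eisenbud--Goto conjecture}, preprint, 2022.

\bibitem[Ko]{Kod} V.~Kodiyalam, \emph{Asymptotic behaviour of Castelnuovo--Mumford regularity}, Proc. Amer. Math. Soc. \textbf{128} (2000), 407--411.

\bibitem[La]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MM]{MM} E.~W.~Mayr and A.~R.~Meyer, \emph{The complexity of the word problems for commutative semigroups and polynomial ideals}, Adv. Math. \textbf{46} (1982), 305--329.

\bibitem[MP]{MP} J.~McCullough and I.~Peeva, \emph{Counterexamples to the Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. \textbf{31} (2018), 473--496.

\bibitem[Mu]{Mum} D.~Mumford, \emph{Varieties defined by quadratic equations}, in: Questions on algebraic varieties (C.I.M.E., Varenna, 1969), Edizioni Cremonese, Rome, 1970, 29--100.

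\bibitem[Ul]{Ull} B.~Ullery, \emph{Designer ideals with high regularity}, Math. Res. Lett. \textbf{21} (2014), 1215--1225.

\end{thebibliography}

\end{document}
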